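# Tight Bounds for Semi-Streaming Edge Coloring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic one-pass W-streaming algorithm that edge-colors an $n$-vertex graph of maximum degree $\Delta$ with $\Delta\cdot2^{O(\sqrt{\log\Delta})}$ colors in $\tilde O(n)$ space. The best previous bound was $\Delta^{4/3+\epsilon}$. We also prove that $\Delta\cdot2^{\Omega(\sqrt{\log\Delta})}$ colors are necessary in this space, even with randomization, when $\Delta$ is a small power of $n$. In particular, no semi-streaming algorithm uses $O(\Delta)$ colors, or even $\Delta\operatorname{polylog}n$ colors.

## 1. Introduction

In the *W-streaming model*, the edges of a simple graph on vertex set $[n]$, of maximum degree at most $\Delta$, arrive in adversarial order. The algorithm makes one pass and may at any time print *records* (edge, color) to a write-only stream. At the end, the records must form a proper edge coloring from a palette $[C]$. We assume $\Delta$ is known; the standard doubling argument [CCZ25] removes this assumption. Logarithms are base 2, and $\tilde O$ hides factors polylogarithmic in $n$.

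### Previous work

The following palette sizes were known in $\tilde O(n)$ space.

| Colors | Type | Source |
|---|---|---|
| $O(\Delta^2)$ | randomized | Behnezhad et al. [BDH+19]; Charikar, Liu [CL21] |
| $O(\Delta^2)$ | deterministic | Ansari, Saneian, Zarrabi-Zadeh [ASZ22] |
| $\tilde O(\Delta^{3/2})$ | randomized | Saneian, Behnezhad [SB24]; Chechik, Mukhtar, Zhang [CMZ24] |
| $\tilde O(\Delta^{4/3+\epsilon})$ | deterministic | Chechik, Chen, Zhang [CCZ25] |

To our knowledge the last bound is the best known, even for randomized algorithms. With $\tilde O(n\sqrt\Delta)$ space, $O(\Delta)$ colors suffice [SB24, GS24]. Whether $O(\Delta)$ colors are possible in near-linear space was asked in [BDH+19]. The earlier lower bounds we know of give only $\Omega(n)$ bits, and only for fewer than $2\Delta$ colors [GS24, CMNS24].

### New results

**Theorem 1.** There is a deterministic one-pass W-streaming algorithm that properly edge-colors every simple graph with $\Delta\cdot2^{O(\sqrt{\log\Delta})}$ colors, using $O(n\log^3n)$ bits of memory.

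**Theorem 2.** Let $n$ be sufficiently large, let $12\log n\le\Delta\le n^{1/25}$, and put $\kappa=2^{\sqrt{\log\Delta}/250}$. Consider any randomized one-pass W-streaming algorithm with at most $\kappa n$ bits of memory and at most $\kappa\Delta$ colors. On some stream of a simple bipartite graph of maximum degree at most $\Delta$, it succeeds with probability less than $2^{-\Delta}$.

**Corollary.** For $2^{\omega((\log\log n)^2)}\le\Delta\le n^{1/25}$, the optimal palette size in $\tilde O(n)$ space is $\Delta\cdot2^{\Theta(\sqrt{\log\Delta})}$, for both deterministic and randomized algorithms.

Unlike [CCZ25], we use non-explicit expanders. They do not depend on the stream and can be found by exhaustive search within the stated space. The rest of the algorithm runs in polynomial time. Sampling the expanders instead gives a polynomial-time algorithm that, with probability $0.999$, meets the bounds of Theorem 1 on all streams simultaneously.

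### Ideas and credit

Batching the stream and classifying vertices by their frequencies at several time scales come from [CMZ24, CCZ25]. Per-vertex shifts come from [SB24, GS24], and grouping vertices to save space comes from [GS24]. Online matching in expanders is used in [CCZ25]; our version follows the ideas of [FFP88, ALM96].

In [CCZ25], only one endpoint of an edge uses the multi-scale structure, which costs a factor equal to the other endpoint's degree in the batch. Our main algorithmic step lets *both* endpoints compress the batch number. This yields a shared label and two short keys, such that the label and either key identify the batch at the corresponding endpoint.

For the lower bound, each vertex on one side is active on its own random Cantor-like set of times. The other side forces each color to be useful at only a few times. A potential argument shows that a small memory cannot match these times to the active times often enough.

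## 2. Two expander lemmas

Given maps $\psi_1,\dots,\psi_D$ on a set $U$, and $S\subseteq U$, write
$$N(S)=\{(y,\psi_y(x)):y\in[D],\ x\in S\}.$$
If the maps are random, call $S$ *free* if the $D|S|$ values $\psi_y(x)$, for $y\in[D]$ and $x\in S$, are independent and uniform.

**Lemma 3.** Let $K\ge1$ be an integer, let $M=\max(|U|,K)$, and let $D\ge16+2\log(M/K)$. Let $\psi_1,\dots,\psi_D$ be random maps from $U$ to a set of size $2^{16}K$. With probability at least $1-2^{-13}/|U|$, every free set $S$ with $|S|\le K$ satisfies $|N(S)|\ge\frac78D|S|$.

*Proof.* Expose the values of a free set of size $s$ one at a time. Each repeats an earlier element of $N(S)$ with probability at most $s/(2^{16}K)$. So the probability that some free set of size $s$ fails is at most
$$\left(\frac{eM}{s}\right)^s2^{Ds}\left(\frac{s}{2^{16}K}\right)^{Ds/8}\le\left(\frac{eM}{s}\,2^{-D}\,\frac{s^2}{K^2}\right)^s\le\left(\frac{2^{-14}s}{M}\right)^s\le\frac{2^{-14s}s}{M}.$$
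Now sum over $s$. ∎

**Lemma 4 (online hashing).** For integers $0\le\nu\le\ell$ there are injective maps
$$\Phi_y=(\mathrm{head}_y,\mathrm{tail}_y):\{0,1\}^\ell\to\{0,1\}^{\ell-\nu+19}\times\{0,1\}^\nu,\qquad y\in[16+2\nu],$$
and a deterministic procedure, called an *$(\ell,\nu)$-hasher*, with the following property. Suppose at most $2^{\ell-\nu+1}$ distinct strings are submitted online. On its first submission, each string $x$ receives a permanent *seed* $y$. Distinct strings receive distinct pairs $(y,\mathrm{head}_y(x))$.

The maps and the procedure need $2^\ell\operatorname{poly}(\ell)$ bits. Given the maps, the procedure takes time $2^{O(\ell)}$.

*Proof.* Apply Lemma 3 to fully random maps, with $U=\{0,1\}^\ell$, $K=2^{\ell-\nu+2}$ and $D=16+2\nu$. Cut each fiber of $\psi_y$ into as few pieces of size at most $2^\nu$ as possible. This gives at most $2^{16}K+2^{\ell-\nu}\le2^{\ell-\nu+19}$ pieces. Let $\mathrm{head}_y(x)$ name the piece containing $x$, and let $\mathrm{tail}_y(x)$ be the position of $x$ in that piece. It now suffices to match each submitted $x$ to its own element of $N(\{x\})$.

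We maintain a set $S$ containing all submitted strings, and a matching of $S$ into $N(S)$. The invariant is that every $x\notin S$ has fewer than $D/2$ neighbors in $N(S)$. When some $x\notin S$ is submitted, add it to $S$. Then repeatedly add any string that violates the invariant.

Suppose there have been $q$ additions of the first kind and $q'$ of the second. While $|S|\le K$, we have $\frac78D(q+q')\le|N(S)|\le Dq+\frac12Dq'$. Hence $q'\le q/3$ and $|S|\le2K/3$. Since $S$ grows one element at a time, its size never reaches $K$.

Let $S_0$ be the set before this submission. By the invariant, every set $B$ of newly added strings satisfies $|N(B)\setminus N(S_0)|\ge\frac38D|B|\ge|B|$. By Hall's theorem the matching extends to all the new strings. ∎

The maps $\Phi_y$ are fixed once for each pair $(\ell,\nu)$. We store a hasher simply as the sequence of distinct strings submitted to it, and replay it in a shared workspace when needed.

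## 3. The algorithm: proof of Theorem 1

### 3.1 Setup

Let $D=16+2\lceil\log n\rceil$. If $\Delta\le2D$, store the graph and color it greedily. Otherwise put
$$k=\lceil\log(\Delta/D)\rceil,\qquad g=\lceil\sqrt k\,\rceil,\qquad\eta=152g,\qquad\Gamma=2^{c_0g},$$
where $c_0$ is an absolute integer constant fixed in Lemma 6.

Let $c_1$ be a large constant. If $n\le\Delta2^{c_1\sqrt{\log\Delta}}$, color each edge $uv$ with $(u+v)\bmod n$, which is proper. So we may assume that every quantity of the form $2^{k+O(\sqrt k)}$ below is at most $n$.

Read the stream in *batches* of $Dn$ edges; the last may be shorter. There are at most $2^k$ batches. Number them by *times* $t=0,1,\dots$, viewed as $k$-bit strings with bit $0$ least significant. For an interval $I=[j,j')$ of bit positions, let $t_I$ be the bits of $t$ in $I$, and let $t_{>I}=\lfloor t/2^{j'}\rfloor$. A *$j$-block* is the set of all times with a given value of $\lfloor t/2^j\rfloor$.

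Partition the vertices into $n'=\lceil n/\Gamma\rceil$ *groups* of size at most $\Gamma$. Let $\deg_t$ denote degree in batch $t$. The *weight* of a group $X$ at time $t$ is
$$w_X(t)=\frac1{D\Gamma}\sum_{u\in X}\deg_t(u).$$
Then
$$\sum_Xw_X(t)\le2n'\qquad\text{and}\qquad\sum_tw_X(t)\le2^k.\tag{1}$$

### 3.2 Types

Whenever $w_X(t)>0$, we give $X$ a *type* $(f_0,\dots,f_h)$ at time $t$. Start with $j_0=0$ and $f_0=\max(0,\lfloor\log w_X(t)\rfloor)$. For $i=1,2,\dots$, while $j_{i-1}<k$, do the following.

1. Let $\ell_i$ be the largest power of two that is at most $f_{i-1}+g$. Put $j_i=\min(k,j_{i-1}+\ell_i)$. The $i$-th *window* is $I_i=[j_{i-1},j_i)$.
2. Consider the $j_{i-1}$-blocks inside the $j_i$-block of $t$. Let $r_i\ge1$ be the number of them that contain a time $t'\le t$ at which the type of $X$ begins with $f_0,\dots,f_{i-1}$.
3. Put $\nu_i=\min(f_{i-1},\,|I_i|-\lfloor\log r_i\rfloor)$ and $f_i=f_{i-1}-\nu_i$. Call $\nu_i$ the *drop* of $I_i$. Note that $0\le\nu_i\le|I_i|$.

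A type determines its windows and drops, and the prefix $f_0,\dots,f_{i-1}$ determines $I_i$.

Let $\Pi$ be the number of sequences of nonnegative integers $(\nu_1,\nu_2,\dots)$ with $\sum_i i\nu_i\le4k$. This is the number of partitions of integers up to $4k$. The classical bound $p(j)\le e^{\pi\sqrt{2j/3}}$ on the partition function gives $\Pi=2^{O(\sqrt k)}$.

**Lemma 5.**

(a) The drops of a type sum to $f_0$.

(b) There are at most $\Pi$ types. Each has at most $4g$ windows and satisfies $\prod_i(1+\nu_i)\le\Pi$.

(c) Any two windows, of any two types, are nested or disjoint.

(d) Fix a group $X$, a type, a window $I$ of that type with drop $\nu$, and a value of $t_{>I}$. Over the times $t$ with this value at which $X$ has this type, $t_I$ takes fewer than $2^{|I|-\nu+1}$ values.

(e) Fix a prefix $f_0,\dots,f_{i-1}$ and a $j_i$-block. There are at most $2^{g+1}n'$ pairs $(X,\beta)$ such that $\beta$ is a $j_{i-1}$-block inside it and $X$ has this prefix at some time in $\beta$.

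*Proof.* We first show by induction on $i$:

> $(*)$ If $f_i>0$, then $X$ has total weight at least $2^{j_i+f_i}$ in the $j_i$-block of $t$.

This is clear for $i=0$. If $i\ge1$ and $f_i>0$, then $f_{i-1}>0$ and $r_i\ge2^{|I_i|-\nu_i}$. By induction, $X$ has weight at least $2^{j_{i-1}+f_{i-1}}$ in each of the $r_i$ counted blocks. Multiplying gives $(*)$.

(a) Since $j_h=k$, statements $(*)$ and (1) force $f_h=0$.

(b) For $i<h$ we have $f_{i-1}+g\le2|I_i|$. Also $f_{h-1}+g\le2k$. Thus $\sum_{i=1}^h(f_{i-1}+g)\le4k$. This gives $h\le4g$ and $\sum_ii\nu_i=\sum_if_{i-1}\le4k$. The drops determine the type, so there are at most $\Pi$ types. The product $\prod_i(1+\nu_i)$ counts the nonnegative sequences dominated coordinatewise by $(\nu_i)$, and $\Pi$ counts all of these.

(c) The $\ell_i$ are nonincreasing powers of two, so $\ell_i$ divides $j_{i-1}$. Hence every window is the intersection of a dyadic interval with $[0,k)$.

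(d) Let $I=I_i$. The number of values is at most the count $r_i$ at the last such time, and $\lfloor\log r_i\rfloor\le|I|-\nu$.

(e) Each $\beta$ occurs with at most $2n'2^{-f_{i-1}}$ groups. This is trivial if $f_{i-1}=0$, and otherwise follows from $(*)$ and (1). There are at most $2^{f_{i-1}+g}$ blocks $\beta$. ∎

### 3.3 Labels and keys

Write the endpoints of an edge $e$ as $e_1<e_2$. We say that $e_i$ has *role* $i$ in $e$. The type of $e_i$ is the type of its group in the batch of $e$. Let $f^{(i)}$ be the first entry of this type, so that in this batch
$$\deg_t(e_i)<2D\Gamma\,2^{f^{(i)}}.\tag{2}$$

**Lemma 6.** For every edge $e$ of the current batch we can compute a *transcript* $\sigma(e)$ and bit strings $\mathrm{lab}(e)$, $\mathrm{key}_1(e)$, $\mathrm{key}_2(e)$ with the following properties.

(i) Transcripts come from a fixed set of size $2^{O(\sqrt k)}$. The transcript determines both types, and the lengths $P,A_1,A_2$ of the three strings.

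(ii) $P+A_1+A_2\le k+\eta$, and $P+A_i\le k+\eta-f^{(i)}$ for $i=1,2$.

(iii) Let $i\in\{1,2\}$. If two edges have the same endpoint in role $i$, and the same $\sigma$, $\mathrm{lab}$ and $\mathrm{key}_i$, then they lie in the same batch.

(iv) The data kept between batches takes $O(n\log n)$ bits.

*Proof.* By Lemma 5(c), the maximal intervals among the windows of the two types partition $[0,k)$. Each such interval $J$ is a window of one endpoint, called *outer* for $J$. It is also a union of windows $I_1,\dots,I_p$ of the other endpoint, called *inner*. If $J$ is a window of both, let $e_1$ be outer.

Let $\nu$ be the outer drop of $J$. Let $\mu_1,\dots,\mu_p$ be the inner drops, and put $\mu=\sum_s\mu_s$. We process each $J$ in three steps. Hashers and lists are identified by names and are created on first use.

**Step 1: the inner endpoint compresses.** For each $s$, submit $t_{I_s}$ to the $(|I_s|,\mu_s)$-hasher named
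$$(\text{inner group},\ \text{inner type},\ I_s,\ t_{>I_s}).$$
By Lemma 5(d), its capacity is not exceeded. Let $y_s$ be the seed returned. Let $z$ be the concatenation of the strings $\mathrm{head}_{y_s}(t_{I_s})$. It has length $\lambda=|J|-\mu+19p$.

Define the *context* to consist of the ordered pair of types, $J$, and $y_1,\dots,y_p$. For a fixed context, $z$ is a function of $t_J$. This function is at most $2^\mu$-to-one, because the omitted tails have $\mu$ bits in total.

**Step 2: the outer endpoint ranks.** Append $t_J$, unless it is already present, to the list named
$$(\text{outer group},\ \text{context},\ t_{>J}).$$
By Lemma 5(d), this list always has fewer than $2^{|J|-\nu+1}$ entries. Suppose $t_J$ is the $b$-th of the entries that map to $z$, and put $a=\lfloor\log b\rfloor$. Then $a\le\mu$ and $a\le|J|-\nu$.

**Step 3: the outer endpoint compresses.** Put $\nu'=\max(0,\nu+a-\mu)$, so $\nu'\le\nu$. Submit $z$ to the $(\lambda,\nu')$-hasher named
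$$(\text{outer group},\ \text{context},\ t_{>J},\ a),$$
and let $y$ be the seed returned.

We check that this is legal. If $\nu'=0$, the capacity exceeds the number of possible strings. Otherwise $\lambda-\nu'\ge|J|-\nu-a\ge0$. Every string submitted to this hasher is the image of at least $2^a$ list entries. So fewer than $2^{|J|-\nu-a+1}\le2^{\lambda-\nu'+1}$ strings are submitted.

**Output for $J$.** Append $\mathrm{head}_y(z)$ to the label. Append $\mathrm{tail}_y(z)$ to the inner endpoint's key. Append the $a$-bit number $b-2^a$ to the outer endpoint's key.

The transcript consists of the two types and, for every $J$, the tuple $(y_1,\dots,y_p,a,y)$.

*Proof of (i).* Fix the types. Since $1+\mu\le\prod_s(1+\mu_s)$, the tuple for $J$ has at most $16^{p+1}(1+\nu)\prod_s(1+\mu_s)^2$ values. Each window of each of the two types is used for exactly one $J$. By Lemma 5(b), there are at most $\Pi^2\cdot16^{8g}\Pi^4$ transcripts. The transcript determines the length of every appended piece.

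*Proof of (ii).* Put $c_J=19(p+1)$. The pieces appended for $J$ have these total lengths:

- label and inner key: $\lambda+19=|J|-\mu+c_J$;
- label and outer key: $\lambda-\nu'+19+a\le|J|-\nu+c_J$;
- all three: $\lambda+19+a\le|J|+c_J$.

Sum over $J$, using $\sum_Jc_J\le19\cdot8g=\eta$ and Lemma 5(a).

*Proof of (iii).* Suppose the edges arrive at times $t\ne t'$. Let $J$ contain the highest bit in which these differ. Then $t_{>J}=t'_{>J}$ and $t_J\ne t'_J$.

Suppose role $i$ is outer for $J$. Then both edges use the same list and the same hasher in Steps 2 and 3. They have the same seed and head, and hence the same $z$. They have the same $a$ and the same key, and hence the same $b$. Thus $t_J=t'_J$, a contradiction.

Suppose role $i$ is inner for $J$. Then the edges have the same $y$, $\mathrm{head}_y(z)$ and $\mathrm{tail}_y(z)$. Since $\Phi_y$ is injective and depends only on $(\lambda,\nu',y)$, they have the same $z$. Let $I_s$ contain the highest differing bit. In Step 1 both edges use the same hasher for $I_s$, and they obtain the same seed and head. Thus $t_{I_s}=t'_{I_s}$, again a contradiction.

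*Proof of (iv).* To compute types, store for each prefix the pairs of Lemma 5(e) seen so far in the current block. Discard a hasher or list for a window $I$ as soon as $t_{>I}$ changes, since its name never recurs.

Every remaining entry can be charged to a prefix and to one of its pairs from Lemma 5(e). Each is charged $2^{O(\sqrt k)}$ times, by the bounds on the numbers of types and contexts. So there are at most $2^{c_0g}n'$ entries, for an absolute constant $c_0$ that does not depend on the group size. We use this $c_0$ in the definition of $\Gamma$. Then there are at most $\Gamma n'\le2n$ entries. Each takes $O(\log n)$ bits, including its name. The maps $\Phi_y$ and the replay workspace take $2^{k+O(\sqrt k)}\le n$ bits. ∎

### 3.4 Coloring a batch

For each $0\le A\le k+\eta$ and $y\in[D]$, take a random map $R_y^A:[n]\to\{0,1\}^{A+17}$. For $u\in[n]$ and $x\in\{0,1\}^A$, padded with zeros, define
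$$\psi_y^A(u,x)=R_y^A(u)\oplus x.$$
Any set of pairs $(u,x)$ with distinct vertices $u$ is free. By Lemma 3 with $K=2^{A+1}$, we can fix the maps so that every such set $S$ satisfies
$$|N(S)|\ge\tfrac78D|S|\qquad\text{if }|S|\le2^{A+1}.\tag{3}$$

Call a seed $y$ *admissible* for $e$ if $R_y^0(e_1)\ne R_y^0(e_2)$. By (3) with $A=0$, every edge has at least $3D/4$ admissible seeds.

For a transcript $\sigma$, put $E_\sigma=16\Gamma\cdot2^{k+\eta-P-A_1-A_2}\ge16$. We color a batch in rounds $r=1,\dots,\lceil\log\Delta\rceil$. In round $r$, the *candidates* of an edge $e$ with transcript $\sigma$ are the colors
$$\Big(\sigma,\ r,\ y,\ R_y^0(e_1),\ \mathrm{lab}(e),\ \psi_y^{A_1}(e_1,\mathrm{key}_1(e)),\ \psi_y^{A_2}(e_2,\mathrm{key}_2(e)),\ j\Big),$$
where $y$ is admissible for $e$ and $j\in[E_\sigma]$.

In each round, scan the uncolored edges. Give each one a candidate that no adjacent edge of this batch has, if such a candidate exists. After the last round, print the colored edges and store the rest. At the end of the stream, color all stored edges greedily with $2\Delta-1$ new colors.

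**Lemma 7.** If two edges at a vertex $u$ share a candidate, then $u$ has the same role in both, and they lie in the same batch. In particular, the coloring is proper.

*Proof.* By admissibility, $u$ has role 1 exactly when $R_y^0(u)$ equals the fourth entry of the color. So $u$ has the same role $i$ in both edges. The map $\psi_y^{A_i}(u,\cdot)$ is injective, so the edges have the same $\mathrm{key}_i$. Now apply Lemma 6(iii). ∎

**Lemma 8.** Every round colors at least half of the batch's remaining edges.

*Proof.* Fix a transcript $\sigma$ and write $E=E_\sigma$. Let $F$ be the set of edges with this transcript that are uncolored when the round starts. Let $F_{u,i}=\{e\in F:e_i=u\}$, and write $\bar\imath=3-i$.

The *buckets* of an edge $e\in F_{u,i}$ at $(u,i)$ are the $D$ pairs
$$\big(y,\ \psi_y^{A_{\bar\imath}}(e_{\bar\imath},\mathrm{key}_{\bar\imath}(e))\big).$$
An edge colored in this round with seed $y$ *occupies* its $y$-th bucket. A bucket is *full* at $(u,i)$ if, at the end of the round, at least $E/2$ edges of $F_{u,i}$ occupy it. At most $2|F_{u,i}|/E$ buckets are full at $(u,i)$.

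Suppose $e\in F$ stays uncolored. For each admissible $y$, all $E$ of its candidates are held by adjacent edges. At least $E/2$ of these edges meet $e$ at the same endpoint $e_i$. By Lemma 7 they lie in $F_{e_i,i}$, so the $y$-th bucket of $e$ at $(e_i,i)$ is full. Hence, for some $i$, at least $3D/8$ buckets of $e$ are full at $(e_i,i)$. We then say that $e$ is *blocked* at $(e_i,i)$.

Let $B$ be a set of at most $2^{A_{\bar\imath}+1}$ edges blocked at $(u,i)$. Their other endpoints are distinct, because the graph is simple. So (3) gives
$$\tfrac78D|B|\le\frac{2|F_{u,i}|}{E}+\tfrac58D|B|.$$
Using (2) and Lemma 6(ii), we obtain
$$|B|\le\frac{8|F_{u,i}|}{DE}<\frac{16\Gamma\,2^{f^{(i)}}}{E}\le2^{A_{\bar\imath}}.$$
So there is no such set $B$ of size $2^{A_{\bar\imath}+1}$, and the bound applies to the set of *all* edges blocked at $(u,i)$. Summing over $(u,i)$, at most $16|F|/(DE)\le|F|/2$ edges stay uncolored. ∎

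### 3.5 Resources

Since $D2^k\le2\Delta$, each transcript accounts for at most
$$\lceil\log\Delta\rceil\cdot D\cdot2^{17}\cdot2^{P+A_1+A_2+34}\cdot E_\sigma=O(\Gamma2^\eta\Delta\log\Delta)$$
colors. By Lemma 6(i), the palette has size $\Delta\cdot2^{O(\sqrt{\log\Delta})}$.

By Lemma 8, at most a $1/\Delta$ fraction of the edges is stored, which is at most $n/2$ edges. A batch, with its labels, keys and colors, takes $O(n\log^2n)$ bits. The maps $R_y^A$ take $O(nDk^2)=O(n\log^3n)$ bits. Everything else is covered by Lemma 6(iv).

Good maps can be found in the same space by enumerating all maps and testing all relevant sets $S$. If the maps are sampled instead, Lemma 3 bounds the total failure probability by
$$2^{-13}\Big(\sum_{\ell\ge0}(\ell+1)2^{-\ell}+\sum_{A\ge0}2^{-A}\Big)<0.001.$$
This proves Theorem 1. ∎

## 4. The lower bound: proof of Theorem 2

Notation in this section is independent of Section 3. Suppose an algorithm with $S=\lfloor\kappa n\rfloor$ bits and $C=\lfloor\kappa\Delta\rfloor$ colors succeeds with probability at least $2^{-\Delta}$ on every valid input. We allow it unlimited computation and a free read-only random string. Extend it arbitrarily to invalid inputs, keeping the same memory bound and palette.

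We use Hoeffding's inequality and the following form of the Chernoff bound. If $X$ is a sum of independent indicators with mean at most $\mu$, then $\mathbb E e^X\le e^{2\mu}$, and so
$$\Pr[X\ge2\mu+x]\le e^{-x}.\tag{4}$$

### 4.1 The hard distribution

Put
$$N=\lfloor n/2\rfloor,\quad H=\lfloor\tfrac13\sqrt{\log\Delta}\rfloor,\quad B=\lceil1.6^H\rceil,\quad\theta=1.7^{-H},\quad m=2/\theta.$$
Let $W$ be the largest multiple of 3 such that $\Delta_0:=B(2W/3)^H\le\Delta/2$. Let $T=W^H$. For large $n$,
$$W\ge2^{8H},\quad\Delta_0\ge\Delta/4,\quad\kappa\le1.01^H,\quad C\le4\cdot1.01^H\Delta_0\le\Delta^2,\quad TB=1.5^H\Delta_0.\tag{5}$$
In particular, $T\le(15/16)^H\Delta_0$.

Consider the complete $W$-ary tree of depth $H$, whose leaves are the times $1,\dots,T$ in order. Divide the children of every internal node into consecutive triples.

The graph has sides $L$ and $R$, each of size $N$. Independently for every $v\in R$ and every triple, one uniformly random member of the triple is *killed for $v$*. Vertex $v$ is *active* at time $t$ if no node on the path from the root to $t$ is killed for $v$. In *batch* $t$, every active $v$ receives $B$ edges to independent uniform vertices of $L$. Each $v\in R$ thus has degree exactly $\Delta_0$.

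This multigraph is simple with probability at least $(1-\Delta_0^2/(2N))^N\ge e^{-\Delta^2/4}$. Conditioned on simplicity, each degree in $L$ has distribution $\mathrm{Bin}(N,\Delta_0/N)$. Some degree then exceeds $\Delta$ with probability at most $Ne^{-\Delta_0/3}\le1/2$.

We can therefore fix the algorithm's random string so that, with probability at least
$$\delta=e^{-\Delta^2},$$
the input is valid and is colored correctly. Let $\mathbb P$ be the distribution of the resulting runs, *not* conditioned on validity. Records printed after the stream ends count as printed during batch $T$.

### 4.2 Memory states nearly determine the used colors

Call a vertex *sound* in a run if it has at most $\Delta$ input edges, and the records involving it list exactly these edges, with multiplicity, in distinct colors. Otherwise call it *faulty*. A monitor with $O(\Delta\log n)$ bits can decide whether a given vertex is sound.

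Let $\gamma$ be the fraction of faulty vertices in $L\cup R$, and put $\varepsilon=\Delta^{-18}$. Attach monitors to $\Delta^{22}$ independent uniform vertices of $L\cup R$. Together they use at most $N$ bits. Let $\mathsf{Acc}$ be the event that all monitored vertices are sound. Averaging over the choice of these vertices,
$$\mathbb E[(\gamma-\varepsilon)\mathbf 1_{\mathsf{Acc}}]=\mathbb E\big[(\gamma-\varepsilon)(1-\gamma)^{\Delta^{22}}\big]\le e^{-\Delta^4}\le\varepsilon\delta.$$
Fix a choice for which the left side is at most $\varepsilon\delta$. Let $\mathbb P'=\mathbb P(\,\cdot\mid\mathsf{Acc})$, with expectation $\mathbb E'$. Since $\mathbb P(\mathsf{Acc})\ge\delta$,
$$\mathbb E'\gamma\le2\varepsilon.\tag{6}$$

Let the *state* $Q_t$ after batch $t$ consist of:

- the algorithm's memory and the monitors' memory;
- for each $v\in R$, the killed member of each of the $H$ triples that meet the path from the root to $t$.

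Let $Q_0$ be constant. A state takes at most $S'=S+N+2NH=O(1.01^HN)$ bits.

A *slot* is a pair (vertex, color) in $(L\cup R)\times[C]$. A record $(uv,c)$ uses the slots $(u,c)$ and $(v,c)$. Let $O_t$ be the set of slots used by records printed during batch $t$. Write $O_{\le t}$ and $O_{>t}$ for the corresponding unions.

The leaves below a triple form an interval. So each kill relevant to batch $t$ is either recorded in $Q_{t-1}$ or independent of the run so far. Hence the $\mathbb P$-law of $(O_t,Q_t)_{t\le T}$ has the form $\prod_tp_t(O_t,Q_t\mid Q_{t-1})$. Conditioning on $\mathsf{Acc}$ only multiplies this by a function of $Q_T$. Therefore, under $\mathbb P'$:

- Given $Q_t$, the sets $O_{\le t}$ and $O_{>t}$ are independent.
- Given all states, the sets $O_t$ are independent, and the law of $O_t$ depends only on $(Q_{t-1},Q_t)$.

Put $\tau=\Delta^{-6}$, so that $\varepsilon=\tau^3$. Define the sets of slots
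$$Z_t=\{s:\mathbb P'(s\in O_{\le t}\mid Q_t)\ge\tau\},\qquad\Lambda_t=\{s:\mathbb P'(s\in O_t\mid Q_{t-1},Q_t)\ge\tau\}.$$
These are fixed functions of $Q_t$ and of $(Q_{t-1},Q_t)$, respectively. We take them to be empty on arguments of $\mathbb P'$-probability zero.

Call a slot *exceptional* if its vertex is faulty, or if it lies in one of the sets
$$O_{\le t}\setminus Z_t,\qquad O_{>t}\cap Z_t,\qquad O_t\setminus\Lambda_t,\qquad\Lambda_t\cap\Lambda_{t'}\quad(t\ne t').$$

**Lemma 9.** With $\mathbb P'$-probability at least $1/2$, at most $N/\Delta$ slots are exceptional.

*Proof.* By definition, a given slot lies in $O_{\le t}\setminus Z_t$ with probability at most $\tau$. The same holds for $O_t\setminus\Lambda_t$. The two independence properties give
$$\tau\,\mathbb E'|O_{>t}\cap Z_t|\le\mathbb E'|O_{>t}\cap O_{\le t}|,\qquad\tau^2\,\mathbb E'|\Lambda_t\cap\Lambda_{t'}|\le\mathbb E'|O_t\cap O_{t'}|.$$
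A slot that is used twice belongs to a faulty vertex. So by (6), both right sides are at most $2\varepsilon\cdot2NC$. The expected fraction of exceptional slots is therefore at most
$$2\varepsilon+T(2\tau+2\varepsilon/\tau)+T^2\varepsilon/\tau^2\le2T^2\tau.$$
Their expected number is at most $4NCT^2\tau\le4N/\Delta^2$. Apply Markov's inequality. ∎

### 4.3 Most edges are printed promptly, in popular colors

Call a color $c$ *popular at time $t$* if $(u,c)\in\Lambda_t$ for at least $\theta N$ vertices $u\in L$. An edge $uv$ of batch $t$, with $v\in R$, is:

- *displaced* if $v$ is sound and a record for $uv$ is printed outside batch $t$;
- *cheap* if $(u,c),(v,c)\in\Lambda_t$ for some color $c$ that is not popular at time $t$.

Let $\Lambda_t^R=\Lambda_t\cap(R\times[C])$.

**Lemma 10.** Except with $\mathbb P$-probability at most $(2T+1)e^{-N}$, all of the following hold.

(a) Every set of at most $N/\Delta$ vertices of $L$ meets at most $4N$ edges.

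(b) Every batch has at most $3S'$ displaced edges.

(c) Every batch $t$ has at most $2B\theta|\Lambda_t^R|+3S'$ cheap edges.

*Proof.* Condition on all kills, so that only the endpoints in $L$ are random.

(a) For a fixed set, the expected number of edges is at most $N$. Apply (4) with $x=2N$, and take a union bound over at most $2^N$ sets.

(b) Fix $t$, and also condition on all other batches. Each possible memory content at the end of batch $t$ then determines all records printed outside batch $t$. Fix one possibility, without conditioning on it. Consider only those $v\in R$ that occur in at most $\Delta$ of its records. An edge of batch $t$ at such a $v$ coincides with one of these records with probability at most $\Delta/N$.

The expected number of coincidences is thus at most $B\Delta$. Apply (4) with $x=S+N$, and take a union bound over the $2^S$ possibilities. Finally, $2B\Delta+S+N\le3S'$.

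(c) Fix $t$ and a possible pair of states, again without conditioning on it. This fixes $\Lambda_t$. An edge at $v$ is cheap with probability at most $\theta\,|\{c:(v,c)\in\Lambda_t\}|$. So the expected number of cheap edges is at most $B\theta|\Lambda_t^R|$. Apply (4) with $x=3S'$, and take a union bound over the $2^{2S'}$ pairs. ∎

### 4.4 Few slots reach a time that is both popular and active

Fix any sequence of states, and hence sets $Z_1,\dots,Z_T$. Also fix any sets $T_c\subseteq[T]$, for $c\in[C]$, with $|T_c|\le m$.

Each slot $(v,c)$ with $v\in R$ defines a *search path* $x_0,\dots,x_H$ in the tree. Here $x_0$ is the root, and $x_{j+1}$ is the first child of $x_j$ whose last leaf $t$ satisfies $(v,c)\in Z_t$. If there is no such child, take the last child. The key property is that the paths down to depth $j$ depend on only $W^j$ states, namely those at the last leaves of the depth-$j$ nodes.

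Let $n_c(x)$ be the number of leaves in the subtree of $x$ that belong to $T_c$. The *$c$-favorite* child of $x$ is the first child that maximizes $n_c$.

A node $y$ of depth $j+1$ is *crowded for $v$* if there are more than $2^HC/W^{j+1}$ colors $c$ for which $y$ is the $c$-favorite child of $x_j(v,c)$. At each depth, at most a $2^{-H}$ fraction of the nodes is crowded for $v$.

Put $\phi_j(v,c)=\sqrt{n_c(x_j)}$ if none of $x_1,\dots,x_j$ is killed or crowded for $v$. Otherwise put $\phi_j(v,c)=0$. Let
$$\Psi_j=\frac1{NC}\sum_{v\in R,\ c\in[C]}\phi_j(v,c),\qquad\rho=\frac{\sqrt5}{3}.$$

**Lemma 11.** Except with $\mathbb P$-probability at most $He^{-N}$, the bound
$$\Psi_H\le\rho^H\sqrt m+4\cdot2^{-H}$$
holds simultaneously for all sequences of states and all such families $(T_c)$.

*Proof.* We have $\Psi_0\le\sqrt m$ and $1/(1-\rho)<4$. So it suffices to show, for each $j<H$, that except with probability $e^{-N}$ all choices satisfy
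$$\Psi_{j+1}\le\rho\Psi_j+2^{-H}.$$

Condition on the kills at depths at most $j$. Fix the family $(T_c)$ and values for the $W^j$ relevant states. This determines all $x_j$, all $\phi_j$, and the crowded nodes of depth $j+1$. The bounds below hold whichever child each search path takes next.

Consider a slot $(v,c)$ with $\phi_j>0$. Let $y$ be the $c$-favorite child of $x_j$, and let $p=n_c(y)/n_c(x_j)$. Every child has at most a $p$ share of $n_c(x_j)$. Every child other than $y$ has at most a $\min(1-p,\frac12)$ share.

If $y$ is crowded for $v$, it follows that $\phi_{j+1}\le\phi_j/\sqrt2\le\rho\phi_j$.

Otherwise, let $\xi_{v,y}$ be the indicator that $y$ is killed for $v$. By Cauchy–Schwarz, $\frac23\sqrt p+\frac13\sqrt{1-p}\le\rho$. Therefore
$$\phi_{j+1}\le\phi_j\big((1-\xi_{v,y})\sqrt p+\xi_{v,y}\sqrt{1-p}\big)\le\rho\phi_j+\phi_j\big(\sqrt{1-p}-\sqrt p\big)\big(\xi_{v,y}-\tfrac13\big).$$

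Averaging over all slots gives
$$\Psi_{j+1}\le\rho\Psi_j+\sum_{v,y}a_{v,y}\big(\xi_{v,y}-\tfrac13\big),\qquad|a_{v,y}|\le\frac{2^H\sqrt m}{NW^{j+1}}.$$
The coefficients $a_{v,y}$ are determined by what we have fixed. Their bound holds because only uncrowded nodes contribute.

Group the sum by $v$ and by triple. This gives $NW^{j+1}/3$ independent terms of mean zero, each ranging over an interval of length at most $2\max|a_{v,y}|$. By Hoeffding's inequality, the sum exceeds $2^{-H}$ with probability at most
$$\exp\!\Big(-\frac{3NW^{j+1}}{2\cdot16^Hm}\Big)\le\exp(-8^HNW^j),$$
where we used $W\ge256^H$ and $m\le2^H$.

There are at most $2^{CT+S'W^j}$ choices of the family and the states. Since $CT\le N$ and $S'\le2^HN$, a union bound finishes the proof. ∎

### 4.5 The contradiction

Under $\mathbb P'$, the conclusions of Lemmas 10 and 11 fail with probability at most $(2T+1+H)e^{-N}/\delta=o(1)$. So some run satisfies the conclusions of Lemmas 9, 10 and 11. Fix such a run, and let $T_c$ be the set of times at which $c$ is popular.

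A nonexceptional slot lies in at most one $\Lambda_t$. The exceptional slots account for at most $TN/\Delta\le N$ memberships in total. Hence
$$|T_c|\,\theta N\le2N\qquad\text{and}\qquad\sum_t|\Lambda_t^R|\le2NC.$$
In particular $|T_c|\le m$, so Lemma 11 applies to this family and to the states of the run.

From the $N\Delta_0$ edges, discard the following.

1. Edges with an endpoint that has an exceptional slot. By Lemma 10(a), and because degrees in $R$ equal $\Delta_0$, there are at most $5N$.
2. Displaced edges. There are at most $3S'T$.
3. Cheap edges. There are at most $4B\theta NC+3S'T$.
4. Edges at $v\in R$ whose arrival time lies in the subtree of a node crowded for $v$. There are at most $NB\cdot H2^{-H}T=H(3/4)^HN\Delta_0$.

Each of these counts is $o(N\Delta_0)$, by (5) and the inequalities $1.01\cdot\frac{15}{16}<1$ and $1.6\cdot1.01<1.7$. So at least $N\Delta_0/2$ edges remain.

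Let $uv$ be a remaining edge, with $v\in R$, arriving in batch $t$. The vertex $v$ is sound and the edge is not displaced. So the edge has its own record, printed during batch $t$, with some color $c$. By soundness, distinct remaining edges give distinct slots $(v,c)$.

The slots $(u,c)$ and $(v,c)$ are nonexceptional members of $O_t$, so both lie in $\Lambda_t$. Since the edge is not cheap, $t\in T_c$.

Since $(v,c)$ is nonexceptional, it lies in $Z_{t'}$ exactly when $t'\ge t$. Its search path therefore ends at $t$. No node on this path is killed for $v$, because $v$ is active at time $t$. No node on it is crowded for $v$, by item 4. Hence $\phi_H(v,c)=1$.

By Lemma 11 and (5),
$$\frac{N\Delta_0}{2}\le NC\,\Psi_H\le4N\Delta_0\cdot1.01^H\Big(\sqrt2\,(17/18)^{H/2}+4\cdot2^{-H}\Big).$$
Since $1.01\sqrt{17/18}<0.99$, the right side is $o(N\Delta_0)$. This contradiction proves Theorem 2. ∎

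The corollary follows from Theorems 1 and 2, because $\kappa$ exceeds every fixed power of $\log n$ when $\log\Delta=\omega((\log\log n)^2)$.

## References

- **[ALM96]** S. Arora, F. T. Leighton, B. Maggs. On-line algorithms for path selection in a nonblocking network. *SIAM J. Comput.*, 1996.
- **[ASZ22]** M. Ansari, M. Saneian, H. Zarrabi-Zadeh. Simple streaming algorithms for edge coloring. ESA 2022.
- **[BDH+19]** S. Behnezhad, M. Derakhshan, M. Hajiaghayi, M. Knittel, H. Saleh. Streaming and massively parallel algorithms for edge coloring. ESA 2019.
- **[CCZ25]** S. Chechik, H. Chen, T. Zhang. Improved streaming edge coloring. ICALP 2025. arXiv:2504.16470.
- **[CL21]** M. Charikar, P. Liu. Improved algorithms for edge colouring in the W-streaming model. SOSA 2021. arXiv:2010.14560.
- **[CMNS24]** Y.-J. Chang, G. Mishra, H. T. Nguyen, F. D. Salim. Round and communication efficient graph coloring. arXiv:2412.12589.
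- **[CMZ24]** S. Chechik, D. Mukhtar, T. Zhang. Streaming edge coloring with subquadratic palette size. ICALP 2024. arXiv:2305.07090.
- **[FFP88]** P. Feldman, J. Friedman, N. Pippenger. Wide-sense nonblocking networks. *SIAM J. Discrete Math.*, 1988.
- **[GS24]** P. Ghosh, M. Stoeckl. Low-memory algorithms for online edge coloring. ICALP 2024. arXiv:2304.12285.
- **[SB24]** M. Saneian, S. Behnezhad. Streaming edge coloring with asymptotically optimal colors. ICALP 2024. arXiv:2305.01714.
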